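\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{C}_b}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Magnetic Schr\"odinger semigroups]{Magnetic Schr\"odinger semigroups: rearrangement and symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semigroup generated by $H_A+V$, where $H_A=-(\nabla-\imath A)^2$ and the magnetic field is bounded from below by a constant $b>0$. We introduce a rearrangement $f\mapsto f^\sharp$ adapted to $b$ and prove the Riesz type inequality
\[
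\int_{\R^N}|g|\,\big|e^{-t(H_A+V)}f\big|\le\int_{\R^N}g^\sharp\, e^{-t(H_b+V_*)}f^\sharp ,
\]
where $H_b$ is the Landau Hamiltonian and $V_*$ is the increasing rearrangement of $V$. This is a sharp diamagnetic inequality which retains the field. We deduce the symmetry of the ground states of fractional and pseudorelativistic Schr\"odinger equations in a constant field of any strength, for every subcritical power, and a Faber--Krahn inequality for the fractional powers of $H_A$.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the magnetic heat equation
\begin{equation}\label{P}
\partial_tu+H_Au+Vu=0\quad\mbox{in }(0,\infty)\times\R^N,\qquad H_A:=-(\nabla-\imath A)^2,
\end{equation}
and with the nonlocal operators $(H_A+m^2)^s$, $s\in(0,1)$, $m\ge0$, obtained from it by subordination. Here $N\ge2$, $u$ is complex valued, $A\in C^1(\R^N,\R^N)$, $0\le V\in L^1_{\rm loc}(\R^N)$, and $H_A+V$ is defined by its quadratic form.

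When $A=0$, the Riesz rearrangement inequality gives
\begin{equation}\label{Riesz}
\int_{\R^N}|g|\,|e^{t\Delta}f|\le\int_{\R^N}g^*e^{t\Delta}f^*,
\end{equation}
where $f^*$ is the symmetric decreasing rearrangement of $|f|$. This is a form of the comparison principle of Talenti \cite{Ta} and Bandle \cite{Ba} (see also \cite{ALT}), and it implies the P\'olya--Szeg\H{o} inequality for every fractional power of $-\Delta$. When $A\neq0$, one usually starts from the diamagnetic inequality
\begin{equation}\label{DI}
|e^{-tH_A}f|\le e^{t\Delta}|f|
\end{equation}
(see \cite{AHS,Si}), which discards the field. The problem we address is to find a counterpart of \eqref{Riesz} and \eqref{DI} in which the field survives.

The two obvious candidates are false. For a planar field $B\ge b>0$, the heat kernel need not be dominated pointwise by that of the constant field $b$; see Erd\H{o}s \cite{E97,E07}. Moreover, \eqref{Riesz} fails if $-\Delta$ is replaced on both sides by the Landau Hamiltonian; see Remark \ref{remfail}.

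The closest positive results are the following. Loss and Thaller \cite{LT} proved sharp $L^p\to L^q$ bounds for $e^{-tH_A}$ in the plane when $B\ge b$. Erd\H{o}s \cite{E96} symmetrized the magnetic Dirichlet integral and proved the planar Faber--Krahn inequality in a constant field; see \cite{GJM,Baur} for later developments. In the lowest Landau level, sharp concentration inequalities are due to Lieb and Solovej \cite{LS} and to Nicola and Tilli \cite{NT}. For nonlinear equations in a constant field, ground states were found in \cite{EL}, and their symmetry was proved for weak fields in \cite{BNV}; the magnetic Pekar functional has recently been treated in \cite{GWY,WZ}. These works concern norms of the semigroup, the local energy, or the lowest Landau level. We know of no rearrangement inequality for the semigroup itself, which is what is needed for nonlocal operators.

A related comparison is used by Ambrosio and d'Avenia \cite{AD} for a fractional magnetic equation. They enclose the magnetic problem between two real ones: the lower bound comes from the diamagnetic inequality and the map $u\mapsto|u|$, and the upper bound from a real profile multiplied by a linear phase. The two bounds meet in the semiclassical limit, where the rescaled field disappears. We replace $|u|$ by a real function $u^\sharp$ for which the two bounds meet \emph{at a fixed field}.

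We write $\R^N=\R^{2n}\times\R^\ell\ni(x,z)$, with $n\ge1$ and $\ell\ge0$, and we assume that, for some $b>0$,
\begin{equation}\label{B}\tag{B}
\sum_{j=1}^n\big(\partial_{x_{2j-1}}A_{2j}-\partial_{x_{2j}}A_{2j-1}\big)\ge nb\quad\mbox{in }\R^N .
\end{equation}
For $N=2$ this means $B\ge b$, and for $N=3$ it means that the third component of the field is at least $b$. The model case is
\[
A_b(x,z)=\tfrac b2(-x_2,x_1,\dots,-x_{2n},x_{2n-1},0),\qquad H_b:=H_{A_b}.
\]
The operator $H_b$ commutes with the magnetic translations $T_yu(x,z)=e^{\imath A_b(y)\cdot x}u(x-y,z)$, $y\in\R^{2n}$. Set
\[
\gamma(x)=\Big(\frac b{2\pi}\Big)^{n/2}e^{-b|x|^2/4},\qquad \tau(x)=\int_{B_{|x|}}\gamma^2\in[0,1).
\]
For $u\in L^2(\R^{2n},\C)$ define $P_u$ on $[0,1]$ by $P_u(\tau(x))=\int_{B_{|x|}}(u^*)^2$ and $P_u(1)=|u|_2^2$. Let $\widehat P_u$ be its least concave majorant, and put
\begin{equation}\label{sharp}
u^\sharp(x):=\gamma(x)\sqrt{\widehat P_u'(\tau(x))}.
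\end{equation}
For $E\subset\R^{2n}$, let $E^*$ be the centered open ball with the same measure, or $\R^{2n}$ if $|E|=\infty$. For $V\ge0$, define $V_*$ by $\{V_*<\sigma\}=\{V<\sigma\}^*$ for all $\sigma$. On $\R^N$, all these operations are performed in $x$ for each fixed $z$.

Our main result reads as follows.

\begin{Th}\label{thmain}
Assume \eqref{B} and $0\le V\in L^1_{\rm loc}(\R^N)$. Then, for all $f,g\in L^2(\R^N,\C)$ and $t\ge0$,
\begin{equation}\label{main}
\int_{\R^N}|g|\,\big|e^{-t(H_A+V)}f\big|\le\int_{\R^N}g^\sharp\, e^{-t(H_b+V_*)}f^\sharp .
\end{equation}
\end{Th}

Equality holds when $A=A_b$, $V=V_*$, $f=f^\sharp$ and $g=g^\sharp$. Now fix $s\in(0,1)$ and $m\ge0$, and let $[u]_A^2\in[0,\infty]$ denote the quadratic form of $(H_A+m^2)^s$. We write $[u]_b$ for $[u]_{A_b}$.

\begin{Cor}\label{cor}
Under the assumptions of Theorem \ref{thmain}, the following hold for $t>0$:
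\begin{enumerate}[label=(\roman*)]
\item $\int_E|e^{-t(H_A+V)}f|^2\le\int_{E^*}(e^{-t(H_b+V_*)}f^\sharp)^2$ for every measurable $E\subset\R^N$;
\item $\|e^{-t(H_A+V)}\|_{L^p\to L^q}\le\|e^{-t(H_b+V_*)}\|_{L^p\to L^q}$ for $1\le p\le2\le q\le\infty$;
\item $[u^\sharp]_b\le[u]_A$ for every $u\in L^2(\R^N,\C)$.
\end{enumerate}
\end{Cor}

For $N=2$ and $V=0$, (ii) is the Loss--Thaller bound. For $\ell=0$, $A=A_b$ and $V=0$, the limit $t\to\infty$ in (i) is the Nicola--Tilli inequality. The limit $t\to0$ in \eqref{main} gives the Faber--Krahn inequality of Erd\H{o}s.

We then turn to the equation
\begin{equation}\label{NLS}
(H_b+m^2)^su+\lambda u=|u|^{p-2}u\quad\mbox{in }\R^N .
\end{equation}
A \emph{ground state} is a nontrivial weak solution which minimizes the quotient $([u]_b^2+\lambda|u|_2^2)/|u|_p^2$.

\begin{Th}\label{thgs}
Let $b>0$, $\lambda>-(nb+m^2)^s$ and $2<p<2N/(N-2s)$. Then \eqref{NLS} has a ground state. Up to a constant phase, a magnetic translation and a translation in $z$, every ground state is positive and has the form $u=e^{-b|x|^2/4}U(|x|,|z|)$, with $U$ nonincreasing in each variable.
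\end{Th}

This covers every nonzero constant field in dimensions two and three. Finally, for a nonempty open set $\Omega\subset\R^{2n}$ of finite measure, let
\[
\lambda_1(\Omega,A)=\inf\big\{[u]_A^2:\ |u|_2=1,\ u=0\mbox{ a.e. outside }\Omega\big\}.
\]

\begin{Th}\label{thfk}
Let $\ell=0$ and assume \eqref{B}. Then $\lambda_1(\Omega,A)\ge\lambda_1(\Omega^*,A_b)$. If $A=A_b$, equality holds if and only if $\Omega$ is a ball up to a null set.
\end{Th}

We stress that $(H_A+m^2)^s$ is the spectral power. It differs from the operator with mid-point prescription studied in \cite{DS,AD} (see \cite{Ic} for a comparison), about which we claim nothing.

Several ingredients of the proof are borrowed. The use of the flux through the level sets of $|u|$ comes from \cite{E96,LT}. The derivative of a least concave majorant is the level function of Halperin \cite{Ha}. The passage from resolvents to semigroups follows \cite{Va,ALT}. The new step is Proposition \ref{key}. It provides a family of test functions for which the magnetic energy is bounded from below by an Ornstein--Uhlenbeck form, and so turns the resolvent equation into a \emph{linear} differential inequality for $u^\sharp$.

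Section \ref{sec2} collects the properties of $u^\sharp$. Theorem \ref{thmain} and Corollary \ref{cor} are proved in Section \ref{sec3}, and Theorems \ref{thgs} and \ref{thfk} in Section \ref{sec4}.

\subsection*{Notations}
We write $|\cdot|_p$ for the $L^p$ norm, $\langle f,g\rangle=\Re\int f\bar g$, $\nabla_A=\nabla-\imath A$ and $H^1_A=\{u\in L^2:\nabla_Au\in L^2\}$. The ball of radius $r$ centered at $0$ in $\R^{2n}$ is $B_r$, and $G_t$ is the heat kernel of $\R^\ell$. Radial functions on $\R^{2n}$ are identified with functions of $\tau\in(0,1)$, so that $\int h\gamma^2dx=\int_0^1h\,d\tau$. For them, a prime means $d/d\tau$.

\section{The cone $\K$}\label{sec2}

Throughout this section $\ell=0$. We consider the closed convex cone
\[
\K=\{\gamma w\in L^2(\R^{2n}):\ w\ge0\mbox{ is radial and nonincreasing}\}.
\]
For $0\le p\in L^1(0,1)$ let $P(\tau)=\int_0^\tau p$, and let $p^\circ$ be the right derivative of the least concave majorant $\widehat P$ of $P$. Recall that $\widehat P$ is continuous, agrees with $P$ at $0$ and $1$, and is affine on each component of the open set $\{\widehat P>P\}$. In particular $\int_0^1p^\circ=\int_0^1p$. In this notation, \eqref{sharp} reads
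\[
(u^\sharp/\gamma)^2=\big((u^*/\gamma)^2\big)^\circ .
\]

\begin{Lem}\label{level}
Let $p,q\in L^1(0,1)$ be nonnegative.
\begin{enumerate}[label=(\roman*)]
\item If $q\le p$, then $q^\circ\le p^\circ$.
\item $\{p^\circ>0\}$ is the smallest interval $(0,\tau_0)$ outside which $p=0$ a.e.
\item $\int_0^1\sqrt{pq}\le\int_0^1\sqrt{p^\circ q^\circ}$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $c\ge0$ let $\tau_p(c)$ be the smallest maximum point of $P(\tau)-c\tau$ on $[0,1]$. It is also the smallest maximum point of $\widehat P(\tau)-c\tau$, so $\{p^\circ>c\}=(0,\tau_p(c))$. The choice $c=0$ gives (ii).

Let $q\le p$ and suppose that $\tau_p(c)<\tau_q(c)$. The integral of $q-c$ between these two points is positive, by the definition of $\tau_q(c)$. So is the integral of $p-c$, against the definition of $\tau_p(c)$. This proves (i).

For (iii) we argue as in \cite{CT}. By (i), for every $c>0$,
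\[
\int_0^1\min\{p,cq\}=\int_0^1\big(\min\{p,cq\}\big)^\circ\le\int_0^1\min\{p^\circ,cq^\circ\}.
\]
We conclude with the identity $4\sqrt{pq}=\int_0^\infty\min\{p,cq\}\,c^{-3/2}dc$.
\end{proof}

\begin{Lem}\label{props}
Let $u,g\in L^2(\R^{2n},\C)$ and let $E$ be measurable.
\begin{enumerate}[label=(\roman*)]
\item $u^\sharp\in\K$ and $|u^\sharp|_2=|u|_2$. Moreover $u^\sharp=u$ if $u\in\K$.
\item $\int|u||g|\le\int u^\sharp g^\sharp$, and hence $|u^\sharp-g^\sharp|_2\le|u-g|_2$.
\item $(\one_Eu)^\sharp\le\one_{E^*}u^\sharp$.
\item $|u^\sharp|_p\le|u|_p$ for $1\le p\le2$, and $|u^\sharp|_p\ge|u|_p$ for $2<p<\infty$. In the latter case, $|u^\sharp|_p=|u|_p<\infty$ implies $u^\sharp=u^*$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (i) is clear. Part (ii) follows from $\int|u||g|\le\int u^*g^*$ and Lemma \ref{level}(iii). Since $(\one_Eu)^*\le\one_{E^*}u^*$, part (iii) follows from Lemma \ref{level}(i) and (ii).

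From $P_u\le\widehat P_u$ we get, for $c>0$,
\[
\int\big((u^*)^2-c\big)_+=\sup_{r\ge0}\int_{B_r}\big((u^*)^2-c\big)\le\int\big((u^\sharp)^2-c\big)_+ .
\]
As the $L^2$ norms agree, we also have $\int\min\{(u^*)^2,c\}\ge\int\min\{(u^\sharp)^2,c\}$. Integrating against $c^{p/2-2}dc$ the first inequality if $p>2$, and the second if $p<2$, we obtain the inequalities in (iv). In the equality case the first inequality is an identity for all $c$. Then $u^*$ and $u^\sharp$ are equimeasurable, and both are symmetric decreasing, so they coincide.
\end{proof}

The comparison between solutions will be expressed by the following relation.

\begin{Def}
For $u\in L^2(\R^{2n},\C)$ and $v\in\K$, we write $u\preceq v$ if
\[
\int|u||g|\le\int v\,g^\sharp\quad\mbox{for all }g\in L^2(\R^{2n},\C).
\]
\end{Def}

This relation is stable under $L^2$ limits, and $u\preceq u^\sharp$ by Lemma \ref{props}(ii).

\begin{Lem}\label{order}
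Let $u\in L^2(\R^{2n},\C)$ and $v\in\K$.
\begin{enumerate}[label=(\roman*)]
\item If $\int_0^\tau u^\sharp/\gamma\le\int_0^\tau v/\gamma$ for all $\tau\in(0,1)$, then $u\preceq v$.
\item If $u\preceq v$ and $V\ge0$, then $e^{-V}u\preceq e^{-V_*}v$.
\end{enumerate}
\end{Lem}

\begin{proof}
Since $g^\sharp/\gamma$ is nonnegative and nonincreasing, the assumption in (i) gives $\int u^\sharp g^\sharp\le\int vg^\sharp$, and we apply Lemma \ref{props}(ii).

If $u\preceq v$, Lemma \ref{props}(iii) gives $\int_E|u||g|\le\int v(\one_Eg)^\sharp\le\int_{E^*}vg^\sharp$. To obtain (ii), take $E=\{V<\sigma\}$ and integrate against $e^{-\sigma}d\sigma$ on $(0,\infty)$.
\end{proof}

We also need some classical facts on $H_b$ (see \cite{AHS}). Its heat kernel is
\begin{equation}\label{Mehler}
e^{-tH_b}(x,y)=\Big(\frac b{4\pi\sinh bt}\Big)^n\exp\Big(-\frac b4\coth(bt)|x-y|^2+\imath A_b(y)\cdot x\Big).
\end{equation}
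On radial functions $H_b$ acts as the harmonic oscillator $-\Delta+b^2|x|^2/4$, whose heat kernel $M_t(x,y)$ is positive. For radial $w$ we have $(H_b-nb)(\gamma w)=\gamma(-\Delta w+bx\cdot\nabla w)$, and therefore
\begin{equation}\label{OU}
e^{-t(H_b-nb)}(\gamma w)(x)=\gamma(x)\int_{\R^{2n}}w\big(e^{-bt}x+\sqrt{1-e^{-2bt}}\,y\big)\gamma(y)^2dy .
\end{equation}
A convolution of symmetric decreasing functions is symmetric decreasing. Hence $e^{-tH_b}$ maps $\K$ into itself, and so does $(1+\delta(H_b-nb))^{-1}$ for every $\delta>0$.

\begin{Rem}\label{remfail}
One cannot replace $\sharp$ by $*$ in \eqref{main}. Let $N=2$ and $f=(x_1+\imath x_2)\gamma$, so that $H_bf=bf$. Since $|f|_\infty<\gamma(0)|f|_2$, the radial function $f^*$ is not a multiple of $\gamma$. Thus $\langle f^*,e^{-tH_b}f^*\rangle<e^{-bt}|f|_2^2=\langle f,e^{-tH_b}f\rangle$ for $t>0$.
\end{Rem}

\section{A comparison result}\label{sec3}

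In this section we prove Theorem \ref{thmain}. We assume \eqref{B}, and until its proof we keep $\ell=0$.

For $u\in H^1_A$ set $\rho=|u|$. Then $\rho\in H^1(\R^{2n})$, and on $\{u\ne0\}$
\[
\frac{\bar u}{|u|}\nabla_Au=\nabla\rho+\imath Y
\]
with $Y$ real (see \cite[Theorem 7.21]{LL}). We put $Y=0$ on $\{u=0\}$. The pointwise diamagnetic inequality consists in dropping $Y$. The next lemma, which is a form of the flux identity of \cite{E96,LT}, shows what $Y$ contributes. We recall that $\nabla\rho=0$ a.e. on the preimage under $\rho$ of any null set.

\begin{Lem}\label{flux}
Let $u\in H^1_A$, let $\xi\ge0$ be a bounded Borel function on $(0,\infty)$, and let $\Psi(\sigma)=\int_0^\sigma r\xi(r)\,dr$. Then
\[
nb\int\Psi(\rho)\le\int\xi(\rho)|\nabla\rho||Y| .
\]
\end{Lem}

\begin{proof}
Suppose first that $u\in C_c^\infty$ and $\xi\in C_c(0,\infty)$. On $\{u\ne0\}$ the field $X=Y/\rho=\Im(\nabla u/u)-A$ is of class $C^1$, and $\Im(\nabla u/u)$ is locally a gradient. The function $\Psi(\rho)\ge0$ is $C^1$ with compact support in $\{u\ne0\}$. By \eqref{B},
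\begin{align*}
nb\int\Psi(\rho)&\le-\sum_{j=1}^n\int\Psi(\rho)\,(\partial_{2j-1}X_{2j}-\partial_{2j}X_{2j-1})\\
&=\int\rho\,\xi(\rho)\sum_{j=1}^n(X_{2j}\partial_{2j-1}\rho-X_{2j-1}\partial_{2j}\rho)\le\int\xi(\rho)|\nabla\rho||Y|.
\end{align*}
The space $C_c^\infty$ is dense in $H^1_A$ by \cite[Theorem 7.22]{LL}. If $u_k\to u$ in $H^1_A$, then along a subsequence the integrands on both sides converge a.e., and they are bounded by $C(|u_k|^2+|\nabla_Au_k|^2)$. So the inequality holds for all $u\in H^1_A$. Finally, a general $\xi$ is the a.e. limit of a uniformly bounded sequence of nonnegative functions in $C_c(0,\infty)$, and we use dominated convergence.
\end{proof}

The choice $\xi=1$ gives $H_A\ge nb$. Next we describe $u^\sharp$ for Sobolev functions.

\begin{Lem}\label{structure}
Let $u\in H^1_A\setminus\{0\}$, $w=u^\sharp/\gamma$ and $O=\{\widehat P_u>P_u\}\subset(0,1)$.
\begin{enumerate}[label=(\roman*)]
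\item $w$ is locally absolutely continuous on $(0,1)$, and it is constant on each component of $O$. Outside $O$ we have $w=\rho^*/\gamma$, and $w'=(\rho^*/\gamma)'$ a.e.
\item There is $\omega:(0,\infty)\to(0,\infty)$, with $\omega(\sigma)$ nondecreasing and $\omega(\sigma)/\sigma$ nonincreasing, such that $w=\omega(\rho^*)$ on $\{\rho^*>0\}$. Moreover $w=0$ on $\{\rho^*=0\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
By the P\'olya--Szeg\H{o} inequality $\rho^*\in H^1$. Hence $h=\rho^*/\gamma$ is locally absolutely continuous on $(0,1)$, and $P_u$ is $C^1$ there, with $P_u'=h^2$. At a point of $(0,1)\setminus O$ the concave function $\widehat P_u$ touches $P_u$ from above, so it is differentiable with derivative $h^2$. On the components of $O$ it is affine. Thus $\widehat P_u\in C^1(0,1)$, $w$ is continuous, and $w=h$ outside $O$.

Let $\tau_1<\tau_2$. If $[\tau_1,\tau_2]\subset O$, then $w(\tau_1)=w(\tau_2)$. Otherwise $w(\tau_i)=h(\tau_i')$, where $\tau_1'\le\tau_2'$ are the first and the last point of $[\tau_1,\tau_2]\setminus O$. In both cases $|w(\tau_1)-w(\tau_2)|\le\int_{\tau_1}^{\tau_2}|h'|$, and (i) follows.

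By Lemma \ref{level}(ii), $\{w>0\}=\{\rho^*>0\}$. Since $\gamma$ is decreasing, the same alternative shows that
\[
1\le\frac{w(\tau_1)}{w(\tau_2)}\le\frac{\rho^*(\tau_1)}{\rho^*(\tau_2)}\qquad\mbox{whenever }\rho^*(\tau_2)>0 .
\]
So $w$ is a function of $\rho^*$ with the required monotonicity properties. If $\rho^*$ is bounded, we extend $\omega$ continuously by a constant beyond $\sup\rho^*$.
\end{proof}

We can now prove the main estimate.

\begin{Prop}\label{key}
Let $u\in H^1_A\setminus\{0\}$ and $w=u^\sharp/\gamma$. Let $\theta\in C^1([0,\infty))$, with $\theta(0)=0$ and $\theta'$ nonnegative and bounded. Then there is $\varphi\in H^1_A$ such that
\begin{equation}\label{key1}
\varphi^\sharp=\gamma\,\theta(w),\qquad\langle u,\varphi\rangle=\int\gamma^2w\,\theta(w),
\end{equation}
and
\begin{equation}\label{key2}
\langle\nabla_Au,\nabla_A\varphi\rangle-nb\langle u,\varphi\rangle\ge\int\gamma^2\theta'(w)|\nabla w|^2 .
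\end{equation}
If $\theta(\sigma)=\sigma$, then $\varphi=u$.
\end{Prop}

\begin{proof}
\textbf{Step 1: the test function.} The function $\omega$ of Lemma \ref{structure} is locally Lipschitz. For $\sigma>0$ put
\[
\alpha=\frac{\sigma\omega'}{\omega}\in[0,1],\qquad\kappa=1-\alpha,\qquad\eta=\frac{\theta(\omega)}{\omega},\qquad\beta=\theta'(\omega),\qquad\zeta=\sigma\eta,
\]
where we choose a Borel representative of $\alpha$, and let $\eta(0)=\zeta(0)=0$. The functions $\eta$ and $\beta$ are nonnegative and bounded, and
\begin{equation}\label{zeta}
\sigma\eta'=\alpha(\beta-\eta),\qquad\zeta'=\alpha\beta+\kappa\eta .
\end{equation}
Thus $\zeta$ is Lipschitz and nondecreasing. We define $\varphi=\eta(\rho)u$. Apply the product rule to $\eta(\max\{\rho,\varepsilon\})u$ and let $\varepsilon\to0$, using that $\sigma\eta'$ is bounded. We find that $\varphi\in H^1_A$ and
\begin{equation}\label{form}
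\langle\nabla_Au,\nabla_A\varphi\rangle=\int\zeta'(\rho)|\nabla\rho|^2+\eta(\rho)|Y|^2 .
\end{equation}

Let $h=\rho^*/\gamma$. If $\chi$ is a bounded Borel function of $\tau$ which is constant on each component of $O$, then
\begin{equation}\label{chi}
\int_0^\tau\chi\,(w^2-h^2)=\chi(\tau)\big(\widehat P_u(\tau)-P_u(\tau)\big),
\end{equation}
because $w=h$ outside $O$ and the integral over each full component vanishes. The function $\eta(\rho^*)$ is of this kind, and $\eta(\rho^*)w=\theta(w)$. Taking $\chi=\eta(\rho^*)$ and letting $\tau\to1$, we obtain the second identity in \eqref{key1}.

Next, $\varphi^*=\zeta(\rho^*)=\gamma\eta(\rho^*)h$. By \eqref{chi} with $\chi=\eta(\rho^*)^2$, the concave function $\int_0^\tau\theta(w)^2$ lies above $P_\varphi$ and agrees with it outside $O$. It is also affine on the components of $O$. Hence it equals $\widehat P_\varphi$, which is the first identity in \eqref{key1}.

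\textbf{Step 2: reduction to a radial expression.} We insert in \eqref{form} the inequality
\[
|Y|^2\ge2\kappa(\rho)|\nabla\rho||Y|-\kappa(\rho)^2|\nabla\rho|^2,
\]
and we apply Lemma \ref{flux} with $\xi=\kappa\eta$. This gives
\[
\langle\nabla_Au,\nabla_A\varphi\rangle\ge\int(\zeta'-\kappa^2\eta)(\rho)\,|\nabla\rho|^2+2nb\int\Psi(\rho),\qquad\Psi'=\sigma\kappa\eta .
\]
By \eqref{zeta}, $\zeta'-\kappa^2\eta=\alpha(\beta+\kappa\eta)\ge0$. Define
\[
\Phi(\sigma)=\int_0^\sigma\sqrt{\alpha(\beta+\kappa\eta)},\qquad\Xi=\sigma\zeta-2\Psi .
\]
Again by \eqref{zeta}, $\Xi'=\sigma\alpha(\beta+\eta)$. Since $\langle u,\varphi\rangle=\int\rho\,\zeta(\rho)$, the left hand side of \eqref{key2} is at least
\begin{equation}\label{PS}
\int|\nabla\Phi(\rho)|^2-nb\int\Xi(\rho)\ \ge\ \int|\nabla\Phi(\rho^*)|^2-nb\int\Xi(\rho^*)=:I .
\end{equation}
Here we used the classical P\'olya--Szeg\H{o} inequality for $\Phi(\rho)$, whose rearrangement is $\Phi(\rho^*)$.

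\textbf{Step 3: computation of $I$.} The function $\Xi(\rho^*)$ is radial, nonincreasing and integrable, so $2n\int\Xi(\rho^*)=\int|x|\,\Xi'(\rho^*)|\nabla\rho^*|$. Therefore
\[
I=\int_{\{\rho^*>0\}}\alpha|\nabla\rho^*|\Big\{(\beta+\kappa\eta)|\nabla\rho^*|-\frac{b|x|}2\rho^*(\beta+\eta)\Big\},
\]
where $\alpha,\beta,\kappa,\eta$ are evaluated at $\rho^*$. By the chain rule, $|\nabla w|=\alpha w|\nabla\rho^*|/\rho^*$ a.e. on $\{\rho^*>0\}$. So the integrand vanishes where $\nabla w=0$.

Almost every point where $\nabla w\neq0$ lies outside $O$. There Lemma \ref{structure}(i) gives $\gamma w=\rho^*$ and $\gamma|\nabla w|=|\nabla\rho^*|-\frac{b|x|}2\rho^*$. Comparing the two expressions for $|\nabla w|$, we find
\[
\alpha|\nabla\rho^*|=\gamma|\nabla w|,\qquad\frac{b|x|}2\rho^*=\kappa|\nabla\rho^*| .
\]
The quantity in braces then equals $\alpha\beta|\nabla\rho^*|$. Thus $I=\int\gamma^2\theta'(w)|\nabla w|^2$, and \eqref{key2} is proved.
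\end{proof}

The estimate yields a comparison between resolvents.

\begin{Prop}\label{resolvent}
Let $\delta>0$ and $f\preceq v_0$. Then
\[
u:=(1+\delta(H_A-nb))^{-1}f\ \preceq\ v:=(1+\delta(H_b-nb))^{-1}v_0 .
\]
\end{Prop}

\begin{proof}
We know that $v\in\K$, and we may assume $u\ne0$. Write $u^\sharp=\gamma w$, $v=\gamma\tilde v$ and $v_0=\gamma\tilde v_0$. Let $W$, $F$, $F_0$ be the primitives in $\tau$ of $w$, $\tilde v$, $\tilde v_0$ which vanish at $0$. Let $J=|\nabla\tau|^2$, a positive continuous function of $\tau\in(0,1)$.

The radial function $\tilde v$ belongs to $H^1_{\rm loc}$ and satisfies
\[
\delta\int_0^1J\tilde v'h'+\int_0^1\tilde vh=\int_0^1\tilde v_0h
\]
for every Lipschitz $h$ which is constant near $0$ and vanishes near $1$. Since $\tilde v'\le0$, this means that
\begin{equation}\label{odev}
\delta J|\tilde v'|+F=F_0\quad\mbox{a.e. in }(0,1).
\end{equation}
Moreover $F(1)=\langle v,\gamma\rangle=\langle v_0,\gamma\rangle=F_0(1)$, because $H_b\gamma=nb\gamma$.

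Now test the equation for $u$ with the function $\varphi$ of Proposition \ref{key}. Since $\langle f,\varphi\rangle\le\int v_0\varphi^\sharp$, we get
\begin{equation}\label{sub}
\delta\int_0^1J\theta'(w)|w'|^2+\int_0^1w\,\theta(w)\le\int_0^1\tilde v_0\,\theta(w).
\end{equation}
Choosing $\theta(\sigma)=1-e^{-k\sigma}$ and letting $k\to\infty$, we obtain $W(1)\le F_0(1)=F(1)$.

Suppose next that $\theta'$ has compact support in the open interval $(w(1^-),w(0^+))$. An integration by parts in \eqref{sub} gives
\[
\int_0^1\Lambda\,\theta'(w)|w'|\le0,\qquad\Lambda:=\delta J|w'|+W-F_0 .
\]
Let $K$ be a compact set on which $w$ is differentiable with $w'<0$. As $w$ is monotone, $w(K)$ is a compact subset of the above interval and $w^{-1}(w(K))=K$. Letting $\theta'$ decrease to $\one_{w(K)}$, we find $\int_K\Lambda|w'|\le0$. Hence
\begin{equation}\label{odew}
\delta J|w'|+W\le F_0\quad\mbox{a.e. in }\{w'<0\}.
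\end{equation}

Put $Z=W-F$. It is continuous on $[0,1]$, its derivative is locally absolutely continuous on $(0,1)$, and $Z(0)=0\ge Z(1)$. By \eqref{odev} and \eqref{odew}, $\delta JZ''\ge Z$ a.e. in $\{w'<0\}$. In $\{w'=0\}$ we have $Z''=-\tilde v'\ge0$ a.e. So $Z$ is convex on any component of $\{Z>0\}$ and vanishes at its endpoints, which is impossible. Thus $W\le F$, and Lemma \ref{order}(i) gives $u\preceq v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
Let first $\ell=0$. We iterate Proposition \ref{resolvent} $k$ times with $\delta=t/k$, and let $k\to\infty$. We obtain
\begin{equation}\label{semi}
f\preceq v\quad\Longrightarrow\quad e^{-tH_A}f\preceq e^{-tH_b}v .
\end{equation}

For general $\ell$ write $f_z=f(\cdot,z)$, and say that $f\preceq v$ if $f_z\preceq v_z$ for a.e. $z$. This relation is stable under limits in $L^2(\R^N)$. By Lemma \ref{props}, $f^\sharp$ is a well defined element of $L^2(\R^N)$, and $f\preceq f^\sharp$. We use Kato's product formula \cite{Ka}: if $S_1,S_2\ge0$ are self-adjoint and their form sum $S$ is densely defined, then $(e^{-tS_1/k}e^{-tS_2/k})^k\to e^{-tS}$ strongly.

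The operator $H_A$ is the form sum of $H_A^x$ and $H_A^z$, defined by the covariant derivatives in $x$ and in $z$ respectively. The semigroup of $H_A^x$ acts on each slice, where \eqref{B} holds. So $f\preceq v$ implies $e^{-tH_A^x}f\preceq e^{-tH_b^x}v$. For $H_A^z$, the diamagnetic inequality \eqref{DI} in $\R^\ell$ gives, for a.e. $z$ and all $g\in L^2(\R^{2n})$,
\[
\int_{\R^{2n}}|(e^{-tH_A^z}f)_z||g|\le\int_{\R^\ell}G_t(z-z')\int_{\R^{2n}}|f_{z'}||g|\,dx\,dz'\le\int_{\R^{2n}}(e^{t\Delta_z}v)_z\,g^\sharp .
\]
Since $\K$ is a closed convex cone, the slices of $e^{t\Delta_z}v=e^{-tH_b^z}v$ belong to $\K$. Hence $e^{-tH_A^z}f\preceq e^{-tH_b^z}v$, and the product formula shows that \eqref{semi} holds in $\R^N$.

Finally $V_*\in L^1_{\rm loc}$, because $\int_{B_r}V_*(\cdot,z)\le\int_{B_r}V(\cdot,z)$. By \eqref{semi}, Lemma \ref{order}(ii) and the product formula again,
\[
e^{-t(H_A+V)}f\preceq e^{-t(H_b+V_*)}f^\sharp .
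\]
Testing each slice with $g_z$ and integrating in $z$, we get \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), take $g=\one_Ee^{-t(H_A+V)}f$ in \eqref{main}. The function $g^\sharp$ vanishes outside $E^*$ and $|g^\sharp|_2=|g|_2$, so the Cauchy--Schwarz inequality gives the claim. Part (ii) follows by duality, since $|f^\sharp|_p\le|f|_p$ and $|g^\sharp|_{q'}\le|g|_{q'}$ by Lemma \ref{props}(iv). Part (iii) follows from \eqref{main} with $V=0$ and the spectral formula
\begin{equation}\label{subord}
[u]_A^2=\frac s{\Gamma(1-s)}\int_0^\infty\Big(|u|_2^2-e^{-m^2t}\langle u,e^{-tH_A}u\rangle\Big)\frac{dt}{t^{1+s}} .\qedhere
\end{equation}
\end{proof}

\section{Proof of Theorems \ref{thgs} and \ref{thfk}}\label{sec4}

Both theorems depend on the equality case in Corollary \ref{cor}(iii). By \eqref{main}, \eqref{subord} and continuity in $t$, the identity $[u^\sharp]_b=[u]_b<\infty$ implies
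\begin{equation}\label{eq}
\langle u,e^{-tH_b}u\rangle=\langle u^\sharp,e^{-tH_b}u^\sharp\rangle\quad\mbox{for all }t\ge0 .
\end{equation}

\begin{Prop}\label{equality}
Let $\ell=0$ and let $u\in L^2(\R^{2n},\C)$ satisfy \eqref{eq}. Assume either that $u^\sharp$ is not a multiple of $\gamma$, or that $u^\sharp=u^*$. Then $u=e^{\imath\vartheta}T_yu^\sharp$ for some $\vartheta\in\R$ and $y\in\R^{2n}$.
\end{Prop}

\begin{proof}
\textbf{Case 1:} $u^\sharp$ is not a multiple of $\gamma$. Fix $t>0$ and set $u_t=e^{-tH_b}u$ and $v_t=e^{-tH_b}u^\sharp=\gamma w$. From \eqref{eq} and its derivative at $2t$,
\begin{equation}\label{eq2}
|u_t|_2=|v_t|_2,\qquad|\nabla_{A_b}u_t|_2=|\nabla_{A_b}v_t|_2 .
\end{equation}
Since $u_t\preceq v_t$, we have $|u_t|_2^2\le\int v_tu_t^\sharp$. This is an equality case in the Cauchy--Schwarz inequality, so $u_t^\sharp=v_t$.

By \eqref{OU}, $w$ is positive and real analytic. It is not constant, because $e^{-tH_b}$ is injective. So $\nabla w\ne0$ a.e. In Lemma \ref{structure} for $u_t$ we therefore have $O=\emptyset$ and $\rho^*=v_t$, where $\rho=|u_t|$.

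Apply Proposition \ref{key} to $u_t$ with $\theta(\sigma)=\sigma$. Since
\[
|\nabla_{A_b}v_t|_2^2-nb|v_t|_2^2=\int\gamma^2|\nabla w|^2,
\]
\eqref{eq2} shows that \eqref{key2} is an equality. Then so is \eqref{PS}, that is, $|\nabla\Phi(\rho)|_2=|\nabla\Phi(\rho^*)|_2$. As $\alpha>0$ a.e. in $(0,\max\rho^*)$, the function $\Phi$ is strictly increasing on this interval, and $\nabla\Phi(\rho^*)\neq0$ a.e.

By the theorem of Brothers and Ziemer \cite{BZ}, a nonnegative function which gives equality in the P\'olya--Szeg\H{o} inequality is a translate of its rearrangement, provided that the latter has a null set of critical points at levels strictly between $0$ and its supremum. (One may apply it to the compactly supported functions $(\Phi(\rho)-c)_+$, $c>0$.) Hence $\rho=v_t(\cdot-y)$ for some $y$.

After a magnetic translation we may assume $y=0$. Then $u_t=v_te^{\imath S}$ with $S$ real and smooth. The function $A_b\cdot\nabla S$ has mean zero on every sphere centered at $0$, so
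\[
|\nabla_{A_b}u_t|_2^2=|\nabla_{A_b}v_t|_2^2+\int v_t^2|\nabla S|^2 .
\]
By \eqref{eq2}, $S$ is constant. The injectivity of $e^{-tH_b}$ gives the conclusion.

\textbf{Case 2:} $u^*=u^\sharp=|u|_2\gamma$. Now \eqref{eq} gives $H_bu=nbu$. Letting $t\to\infty$ in \eqref{Mehler}, we find
\[
u(y)=\gamma(0)\int u\,\overline{T_y\gamma}\quad\mbox{for all }y .
\]
The continuous function $|u|$ vanishes at infinity, so it attains at some $y$ its supremum $u^*(0)=\gamma(0)|u|_2$. By the equality case in the Cauchy--Schwarz inequality, $u$ is a multiple of $T_y\gamma$.
\end{proof}

Let $X=\{u\in L^2(\R^N,\C):[u]_b<\infty\}$. It is a Hilbert space with norm $[\,\cdot\,]_b$, since $H_b\ge nb$.

\begin{Lem}\label{compact}
If $u\in X$, then $\||u|\|_{H^s(\R^N)}\le C[u]_b$. Moreover, the restriction $X\to L^2(E)$ is compact for every set $E$ of finite measure.
\end{Lem}

\begin{proof}
The first claim follows from \eqref{DI} and \eqref{subord}. By the spectral theorem $|u-e^{-tH_b}u|_2\le t^{s/2}[u]_b$, and $\one_Ee^{-tH_b}$ is a Hilbert--Schmidt operator by \eqref{DI}. So the restriction is a norm limit of compact operators.
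\end{proof}

\begin{proof}[Proof of Theorem \ref{thgs}]
By the assumption on $\lambda$, the expression $\|u\|^2=[u]_b^2+\lambda|u|_2^2$ defines an equivalent norm on $X$. By Lemma \ref{compact} and the Sobolev inequality, $\Sigma=\inf\|u\|^2/|u|_p^2$ is positive.

\textbf{Step 1: existence.} Let $|u_k|_p=1$ and $\|u_k\|^2\to\Sigma$. A bounded sequence in $H^s(\R^N)$ whose $L^2$ norms on unit balls tend to zero uniformly tends to zero in $L^p$ (see \cite[Lemma 2.2]{FQT}). We apply this to $|u_k|$ and use Lemma \ref{compact}. After magnetic translations and translations in $z$, a subsequence converges weakly in $X$ and a.e. to some $u\ne0$. With $a=|u|_p^p\in(0,1]$, the Brezis--Lieb lemma gives
\[
\Sigma=\|u\|^2+\lim_k\|u_k-u\|^2\ge\Sigma\big(a^{2/p}+(1-a)^{2/p}\big).
\]
Hence $a=1$, $u$ is a minimizer, and a multiple of $u$ is a ground state.

\textbf{Step 2: symmetry in $x$.} Let $u$ be any ground state. We have $\|u^\sharp\|\le\|u\|$ and $|u^\sharp|_p\ge|u|_p$, so both are equalities. Thus \eqref{eq} holds, and $u_z^\sharp=u_z^*$ for a.e. $z$ by Lemma \ref{props}(iv). If $\ell=0$, Proposition \ref{equality} gives $u=e^{\imath\vartheta}T_yu^\sharp$.

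Let $\ell\ge1$. Then
\[
\langle u,e^{-tH_b}u\rangle=\iint G_t(z-z')\,\langle u_z,e^{-tH_b^x}u_{z'}\rangle\,dz\,dz',
\]
and Theorem \ref{thmain} in $\R^{2n}$ applies to each pair of slices. We use \eqref{eq} for rational $t$, and then continuity in $t$. We find that, for a.e. $(z,z')$,
\begin{equation}\label{pairs}
\langle u_z,e^{-tH_b^x}u_{z'}\rangle=\langle u_z^\sharp,e^{-tH_b^x}u_{z'}^\sharp\rangle\quad\mbox{for all }t\ge0 .
\end{equation}
Average in $z'$ over balls shrinking to a Lebesgue point $z$ of the $L^2(\R^{2n})$-valued maps $z\mapsto u_z$ and $z\mapsto u_z^\sharp$. This shows that \eqref{pairs} also holds with $z'=z$, for a.e. $z$. By Proposition \ref{equality}, $u_z=e^{\imath\vartheta(z)}T_{y(z)}u_z^\sharp$ for a.e. $z$.

Fix one such $z_0$, with $u_{z_0}\ne0$, for which \eqref{pairs} holds with $z'=z_0$ and a.e. $z$. After a change of phase and a magnetic translation of $u$, we may assume $u_{z_0}=u_{z_0}^\sharp$. For a.e. $z$ with $u_z\neq0$, \eqref{pairs} at $t=0$ reads
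\[
\int\cos\big(\vartheta(z)+A_b(y(z))\cdot x\big)\,u_z^\sharp(x-y(z))\,u_{z_0}^\sharp(x)\,dx=\int u_z^\sharp u_{z_0}^\sharp>0 .
\]
Without the cosine, the left hand side is at most the right hand side, since both functions are symmetric decreasing. So the cosine equals $1$ on a set of positive measure. This forces $y(z)=0$ and $e^{\imath\vartheta(z)}=1$. Thus in all cases we may assume $u=u^\sharp$.

\textbf{Step 3: positivity and symmetry in $z$.} On functions which are radial in $x$, the operator $e^{-tH_b}$ has the positive kernel $M_t(x,x')G_t(z-z')$. Let $0\le\psi\in L^2(\R^N)\setminus\{0\}$ be radial in $x$. By subordination, $\phi=((H_b+m^2)^s+\lambda)^{-1}\psi$ is positive a.e. Testing \eqref{NLS} with $\phi$, we get $\int u\psi=\int u^{p-1}\phi>0$. Hence $u>0$ a.e.

If $\ell\ge1$, let $\tilde u(x,\cdot)$ be the symmetric decreasing rearrangement of $u(x,\cdot)$ in $\R^\ell$. The function $\tilde u$ is radial in $x$ and has the same $L^2$ and $L^p$ norms as $u$. By the Riesz inequality,
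\[
\iint u(x,z)G_t(z-z')u(x',z')\,dz\,dz'\le\iint\tilde u(x,z)G_t(z-z')\tilde u(x',z')\,dz\,dz' .
\]
By \eqref{subord} and the minimality of $u$, this is an equality for a.e. $(t,x,x')$. Since $G_t$ is strictly symmetric decreasing, equality holds only if $u(x,\cdot)$ and $u(x',\cdot)$ are translates of their rearrangements by the same vector (see \cite[Theorem 3.9]{LL}). So $u=\tilde u$ after a translation in $z$. Together with $u=u^\sharp$, this gives the stated form of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thfk}]
If $u$ vanishes outside $\Omega$, then $u^\sharp$ vanishes outside $\Omega^*$ by Lemma \ref{props}(iii). So the inequality follows from Corollary \ref{cor}(iii). For $A=A_b$, balls give equality because of the magnetic translations.

Conversely, assume that $\lambda_1(\Omega,A_b)=\lambda_1(\Omega^*,A_b)$. By Lemma \ref{compact} there is a minimizer $u$ for $\Omega$. Then $u^\sharp$ is a minimizer for $\Omega^*$, and \eqref{eq} holds. As $u^\sharp$ has compact support, it is not a multiple of $\gamma$. Proposition \ref{equality} gives $u=e^{\imath\vartheta}T_yu^\sharp$.

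We claim that $u^\sharp>0$ in $\Omega^*$. Otherwise $u^\sharp$ vanishes on an annulus contained in $\Omega^*$. Let $\psi\ge0$ be a nonzero smooth radial function supported in this annulus. The Euler--Lagrange equation for $u^\sharp$ and the polarized form of \eqref{subord} give
\[
0=-\frac s{\Gamma(1-s)}\int_0^\infty e^{-m^2t}\langle\psi,e^{-tH_b}u^\sharp\rangle\frac{dt}{t^{1+s}},
\]
which is impossible because $M_t>0$. Therefore $\Omega$ contains the ball $y+\Omega^*$ up to a null set. The two sets have the same measure, so they coincide up to a null set.
\end{proof}

\end{document}
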